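# Uniform normal structure implies superreflexivity

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every Banach space with uniform normal structure is superreflexive. Such spaces were previously known to be reflexive and of nontrivial type. It suffices to assume the defining inequality for finite sets, or even to improve the trivial bound for $n$-point sets for a single $n$. The result follows from a cyclic, almost isometric form of James's separation theorem, which we prove by taking barycenters and subdividing. As consequences, uniform normal structure is a super-property, and a space can be renormed to have it if and only if it is superreflexive.

## 1. Introduction

All Banach spaces are real and nonzero. For a nonempty bounded set $A$, put
$$r(A)=\inf_{b\in\operatorname{conv}A}\ \sup_{a\in A}\|a-b\|.$$
For a convex set $K$ with more than one point, put
$$\Lambda(K)=\sup\Big\{\frac{r(A)}{\operatorname{diam}A}: A\subset K\text{ bounded},\ \operatorname{diam}A>0\Big\}\le 1.$$
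Define $\Lambda_{\rm fin}(K)$ by restricting to finite sets, and $\Lambda_n(K)$, for $n\ge2$, by restricting to sets with at most $n$ points. Taking $b$ to be the centroid gives the trivial bound $\Lambda_n(K)\le 1-1/n$.

A Banach space $X$ has *normal structure* if $r(A)<\operatorname{diam}A$ for every closed bounded convex set $A$ with more than one point. It has *uniform normal structure* if $\Lambda(X)<1$ (Gillespie–Williams [8]). The number $1/\Lambda(X)$ is Bynum's normal structure coefficient [5], and $2\Lambda(X)$ is the self-Jung constant. Uniform normal structure is a basic hypothesis of metric fixed point theory. For example, it gives fixed points for uniformly Lipschitz maps with constant close to $1$ [6].

### Previously known results

- Uniformly convex spaces have uniform normal structure [5]. By Enflo's theorem [7], every superreflexive space can therefore be renormed to have it.
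- Bae [2] and Maluta [15] proved that uniform normal structure implies reflexivity.
- Amir [1] showed that it implies B-convexity, that is, nontrivial type. He also showed that $\Lambda(X)=\Lambda_{\rm fin}(X)$ when $X$ is reflexive.

Whether uniform normal structure implies superreflexivity is a long-standing question, which to my knowledge has remained open since this work of the 1980s. See [9, 19] for background. The results above do not decide it. The $\ell_2$-sum of a suitable sequence of finite-dimensional subspaces of James's nonreflexive space of type 2 [14] is reflexive and has type 2, but is not superreflexive.

### New results

A closed bounded convex set is *super weakly compact* if its ultrapowers are weakly compact. A space is superreflexive exactly when its unit ball is super weakly compact.

**Theorem A.** *Every Banach space with uniform normal structure is superreflexive. More generally, $X$ is superreflexive whenever $\Lambda_n(X)<1-1/n$ for some $n$. Likewise, a closed bounded convex set $K$ with $\Lambda_n(K)<1-1/n$ for some $n$ is super weakly compact.*

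Call a nonempty proper subset of $[n]=\{1,\dots,n\}$ an *arc* if its elements are consecutive modulo $n$. Theorem A follows from the next result.

**Theorem B.** *Let $K$ be a closed bounded convex set that is not super weakly compact. For every $n\ge2$ and $0<\lambda<1$ there are $p_1,\dots,p_n\in K$ such that, for every arc $I$,*
$$\operatorname{dist}\big(\operatorname{conv}\{p_i:i\in I\},\ \operatorname{conv}\{p_i:i\notin I\}\big)>\lambda\operatorname{diam}\{p_1,\dots,p_n\}.$$

The essential point is that $\lambda$ may be arbitrarily close to $1$. Arcs cannot be replaced by unions of two arcs (Section 5).

**Theorem C.** *Every Banach space satisfies $\Lambda(X)=\Lambda_{\rm fin}(X)$. Hence $\Lambda(Y)\le\Lambda(X)$ whenever $Y$ is finitely representable in $X$. Moreover, the following are equivalent.*

1. *$X$ has uniform normal structure.*
2. *$\Lambda_n(X)<1-1/n$ for some $n$.*
3. *Every Banach space finitely representable in $X$ has normal structure.*
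4. *There is $\kappa>1$ such that $\kappa\,\mathbb E\|\xi-\mathbb E\xi\|^2\le\mathbb E\|\xi-\xi'\|^2$ for all independent, identically distributed, finitely valued random vectors $\xi,\xi'$ in $X$.*

The best constant in (4) is the quadratic Jensen modulus of Naor and Oleszkiewicz [16]. It therefore equals $1$ in every non-superreflexive space.

**Corollary D.** *A Banach space has an equivalent norm with uniform normal structure if and only if it is superreflexive. Moreover, for each $\lambda<1$ there are $q,C<\infty$ such that every space with $\Lambda(X)\le\lambda$ has a $C$-equivalent norm whose modulus of convexity is at least $C^{-1}(t/2)^q$ for $0<t\le2$.*

### Method and credit

Our finite-set condition is a convex-hull version of a notion of Bregman and Incerti-Medici [3]. They call $b$ a *$\lambda$-barycenter* of a finite set $P$ if $d(b,p)\le\lambda\operatorname{diam}P$ for all $p\in P$. They choose such points equivariantly and subdivide, so that diameters shrink by the factor $\lambda$ at each round. Their application is to boundaries of convex sets in CAT(0) spaces.

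We apply a loosely similar shrinking step to a periodic configuration in the simplex spanned by a James sequence. A barycenter usually has mass on both sides of a given point. Periodicity lets us join the right part in one period to the left part in the next. After subdivision we obtain a configuration of the original kind, whose diameter has shrunk by the factor $\lambda$ up to one boundary term (Proposition 5). This contradicts a growth estimate (Proposition 6).

Interlaced blocks and shifts go back to James [11]. Section 2 adapts the spreading-model techniques of Brunel and Sucheston [4] to convex sets. Those techniques have been used for other questions about superreflexivity in [17] and [20].

Apart from Ramsey's theorem and elementary compactness, the proofs of Theorems A and B use only the following result. Call $x_1,\dots,x_m$ *$\theta$-separated* if
$$\operatorname{dist}\big(\operatorname{conv}\{x_1,\dots,x_k\},\operatorname{conv}\{x_{k+1},\dots,x_m\}\big)\ge\theta\qquad(1\le k<m).$$

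**James's criterion** ([12] for unit balls; see [10, Proposition 3.2] for sets). *If a closed bounded convex set is not super weakly compact, then for some $\theta>0$ it contains $\theta$-separated sequences of every finite length.*

## 2. A spreading model of a convex set

Fix $n\ge2$ and $0<\lambda<1$. Let $\mathcal I$ be the family of nonempty proper intervals of $[n]$. For $I\in\mathcal I$, let $\mathcal C_I$ be the set of $c\in\mathbb R^n$ satisfying
$$c_i\ge0\ \ (i\in I),\qquad c_i\le0\ \ (i\notin I),\qquad \sum_{i\in I}c_i=1,\qquad\sum_{i\notin I}c_i=-1.$$
The set $\mathcal C=\bigcup_{I\in\mathcal I}\mathcal C_I$ is compact.

Suppose that Theorem B fails for $K,n,\lambda$. For every arc, either the arc or its complement belongs to $\mathcal I$. Thus
$$\min_{c\in\mathcal C}\Big\|\sum_i c_ip_i\Big\|\le\lambda\max_{i,j}\|p_i-p_j\|\qquad\text{for all }p_1,\dots,p_n\in K.\tag{1}$$
Rescale so that $\operatorname{diam}K\le1$, and take $\theta$ from James's criterion. We will reach a contradiction in Section 3.

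Let $V$ be the space of finitely supported functions $\mathbb Q\to\mathbb R$ with sum zero. Let $\Pi$ be the set of finitely supported probability vectors on $\mathbb Q$. Write $a<b$ if the support of $a$ lies entirely to the left of the support of $b$. The *pattern* of a finitely supported function is the list of its nonzero values, read from left to right.

**Lemma 1.** *There is a seminorm $|\cdot|_*$ on $V$ with the following properties.*

- **(a)** *$|a|_*$ depends only on the pattern of $a$.*
- **(b)** *$|a|_*\le\frac12\|a\|_1$.*
- **(c)** *$|\mu-\nu|_*\ge\theta$ whenever $\mu,\nu\in\Pi$ and $\mu<\nu$.*
- **(d)** *For all $p_1,\dots,p_n\in\Pi$ there is $c\in\mathcal C$ with $|\sum_i c_ip_i|_*\le\lambda\max_{i,j}|p_i-p_j|_*$.*

*Proof.* Each $y\in K^k$ defines a seminorm $\rho_y(a)=\|\sum_i a_iy_i\|$ on the sum-zero vectors of $\mathbb R^k$. Since $K$ is convex and has diameter at most $1$, we have $\rho_y(a)\le\frac12\|a\|_1$. By the Arzelà–Ascoli theorem, these seminorms form a totally bounded set for the uniform distance on $\{\|a\|_1\le1\}$.

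Fix $m$. For each $k\le m$, partition this set into finitely many pieces of diameter at most $1/m$. Colour the $k$-term subsequences of a very long $\theta$-separated sequence accordingly. Subsequences remain $\theta$-separated. Applying the finite Ramsey theorem for each $k\le m$, we obtain a $\theta$-separated sequence $x^m_1,\dots,x^m_m$ in $K$ such that
$$|\rho_y(a)-\rho_{y'}(a)|\le\|a\|_1/m\tag{2}$$
for any two of its subsequences $y,y'$ of equal length.

Fix a free ultrafilter $\mathcal U$ on $\mathbb N$. If $a\in V$ has pattern $(a_1,\dots,a_k)$, define
$$|a|_*=\lim_{m,\mathcal U}\Big\|\sum_{i=1}^k a_ix_i^m\Big\|.$$
By (2), for every finite set $T=\{t_1<\dots<t_l\}$ containing the support of $a$,
$$|a|_*=\lim_{m,\mathcal U}\Big\|\sum_{j=1}^l a(t_j)x_j^m\Big\|.\tag{3}$$
Hence $|\cdot|_*$ is a seminorm satisfying (a), (b) and (c).

For (d), let $T$ contain the supports of all the $p_i$. For $m\ge l$, put $p_i^m=\sum_jp_i(t_j)x_j^m\in K$, and choose $c^m\in\mathcal C$ witnessing (1) for these points. Let $c=\lim_{\mathcal U}c^m\in\mathcal C$. Then
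$$\Big\|\sum_i c_ip_i^m\Big\|\le\lambda\max_{i,j}\|p_i^m-p_j^m\|+\tfrac12\|c-c^m\|_1.$$
Pass to the limit using (3). ∎

**Lemma 2 (subdivision).** *Let $t_1,\dots,t_l>0$ have sum $1$. Replacing one entry $s$ of the pattern of $a\in V$ by the consecutive entries $t_1s,\dots,t_ls$ does not increase the seminorm.*

*Proof.* Choose $l$ increasing rational numbers so close to the position of that entry that moving the entry to any of them preserves the pattern. Let $a^{(j)}$ be the result of moving it to the $j$-th one. Then $\sum_jt_ja^{(j)}$ has the required pattern. Its seminorm is at most $\sum_jt_j|a^{(j)}|_*=|a|_*$. ∎

**Lemma 3 (deletion).** *Suppose $a'<z<a''$, where $z\in V$ and $a'+a''\in V$. Either of $a',a''$ may be zero. Then*
$$|a'+a''|_*\le|a'+z+a''|_*.$$

*Proof.* Let $z$ have pattern $(z_1,\dots,z_k)$, and let $L\ge k$. Choose rationals $t_1<\dots<t_{L+k-1}$ strictly between the supports of $a'$ and $a''$. For $0\le j<L$, let $z^{(j)}$ take the value $z_i$ at $t_{i+j}$ for $1\le i\le k$, and vanish elsewhere. Put $\bar z=L^{-1}\sum_jz^{(j)}$. By (a) and convexity,
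$$|a'+\bar z+a''|_*\le|a'+z+a''|_*.$$
Since $\sum_i z_i=0$, the function $\bar z$ vanishes at $t_k,\dots,t_L$. It has at most $2k$ other entries, each of absolute value at most $\|z\|_1/L$. By (b), $|\bar z|_*\le k\|z\|_1/L$. Let $L\to\infty$. ∎

## 3. Shrinking by barycenters

A *$k$-block* is the uniform probability vector on a $k$-point subset of $\mathbb Q$. Given $k$-blocks $u_1<v_1<\dots<u_M<v_M$, put
$$D(M,k)=\Big|\sum_{m=1}^M(u_m-v_m)\Big|_*,\qquad D_M=\inf_{k\ge1}D(M,k).$$
By (a), these numbers do not depend on the choice of blocks. By (b), they are at most $M$.

**Lemma 4.** *If $\mu_1<\nu_1<\dots<\mu_M<\nu_M$ belong to $\Pi$, then*
$$D_M\le\Big|\sum_{m=1}^M(\mu_m-\nu_m)\Big|_*.$$

*Proof.* By (b) and approximation, we may assume that all entries are rational, with a common denominator $k$. Subdivide each entry $\pm l/k$ of the sum into $l$ entries $\pm1/k$. This gives the pattern defining $D(M,k)$, and Lemma 2 applies. ∎

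**Proposition 5 (shrinking).** *For all $M$ and $k$,*
$$D_M\le\lambda D(M,k)+1.$$
*Consequently $D_M\le1/(1-\lambda)$ for every $M$.*

*Proof.* Choose $k$-blocks $u_{m,i}$, for $1\le m\le M+1$ and $i\in[n]$, in lexicographic order:
$$u_{1,1}<\dots<u_{1,n}<u_{2,1}<\dots<u_{M+1,n}.$$
Define
$$p_i=\frac1M\sum_{m=1}^Mu_{m,i}\in\Pi.$$
For $i<j$, the blocks of $p_i$ and $p_j$ alternate. Hence $|p_i-p_j|_*=D(M,k)/M$. By (d), there are $I\in\mathcal I$ and $c\in\mathcal C_I$ such that
$$\Big|M\sum_i c_ip_i\Big|_*\le\lambda D(M,k).\tag{4}$$

For $1\le m\le M+1$, put
$$L_m=\sum_{i<\min I}|c_i|u_{m,i},\qquad \mu_m=\sum_{i\in I}c_iu_{m,i},\qquad R_m=\sum_{i>\max I}|c_i|u_{m,i}.$$
These are nonnegative vectors of masses $t$, $1$ and $1-t$, where $t\in[0,1]$ does not depend on $m$. Therefore
$$\nu_m=R_m+L_{m+1}\qquad(1\le m\le M)$$
is a probability vector, and $\mu_1<\nu_1<\dots<\mu_M<\nu_M$. Moreover,
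$$M\sum_i c_ip_i=\sum_{m=1}^M(\mu_m-L_m-R_m)=\sum_{m=1}^M(\mu_m-\nu_m)+(L_{M+1}-L_1).$$
The last term lies in $V$ and has seminorm at most $t\le1$, by (b). Lemma 4 and (4) now give $D_M\le\lambda D(M,k)+1$.

Taking the infimum over $k$ gives $D_M\le\lambda D_M+1$. ∎

**Proposition 6 (growth).** *Let $d=|\mathcal I|$. For every integer $h\ge0$,*
$$D_{d^h}\ge\tfrac12\theta\lambda^{-h}.$$

*Proof.* Fix $k$ and $k$-blocks $u_1<v_1<u_2<v_2<\cdots$. Put $z_m=u_m-v_m$ and
$$G_M=\max\Big\{\Big|\sum_{m=1}^M\varepsilon_mz_m\Big|_*:\varepsilon_m\in\{-1,0,1\}\Big\}.$$
By (c), $G_M\ge G_1\ge\theta$. By Lemma 3, every subsum of $z_1+\dots+z_M$ has seminorm at most $D(M,k)$. Separating positive and negative signs gives
$$G_M\le2D(M,k).\tag{5}$$

We claim that $G_M\le\lambda G_{dM}$. Order $\mathcal I$ arbitrarily. Choose vectors $y_I\in V$, for $I\in\mathcal I$, with successive supports, each having the pattern of a vector that attains $G_M$. Let $w$ be the sum of their negative parts $\max(-y_I,0)$, and let $s=\|w\|_1>0$. Define
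$$p_i=\frac1s\Big(w+\sum_{I\ni i}y_I\Big)\qquad(i\in[n]).$$
Each $p_i$ is nonnegative and has sum $1$, so $p_i\in\Pi$.

The vector $s(p_i-p_j)$ is a combination of the $y_I$ with coefficients in $\{-1,0,1\}$. It therefore has the pattern of a signed sum of at most $dM$ of the $z_m$. Hence
$$s|p_i-p_j|_*\le G_{dM}.$$

On the other hand, let $J\in\mathcal I$ and $c\in\mathcal C_J$. Since $\sum_i c_i=0$,
$$s\sum_i c_ip_i=\sum_{I\in\mathcal I}\Big(\sum_{i\in I}c_i\Big)y_I.$$
The coefficient of $y_J$ is $1$. Deleting the other terms one at a time by Lemma 3 gives
$$s\Big|\sum_i c_ip_i\Big|_*\ge|y_J|_*=G_M.$$
The claim now follows from (d).

Iterating gives $G_{d^h}\ge\theta\lambda^{-h}$. By (5), $D(d^h,k)\ge\frac12\theta\lambda^{-h}$. This holds for every $k$. ∎

**Proof of Theorem B.** If the theorem failed, Propositions 5 and 6 would give
$$\tfrac12\theta\lambda^{-h}\le\frac1{1-\lambda}\qquad\text{for every }h,$$
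which is impossible. ∎

**Proof of Theorem A.** Suppose $K$ is not super weakly compact. Fix $n\ge2$ and $0<\lambda<1$, and let $P=\{p_1,\dots,p_n\}$ be given by Theorem B. The strict inequality there forces $\operatorname{diam}P>0$.

Let $b=\sum_ja_jp_j$ be a convex combination. Choose $i$ with $a_i\le1/n$. Then
$$p_i-b=(1-a_i)(p_i-b')\quad\text{for some }b'\in\operatorname{conv}\{p_j:j\ne i\}.$$
Since $\{i\}$ is an arc, $\|p_i-b\|\ge(1-1/n)\lambda\operatorname{diam}P$. Letting $\lambda\to1$ shows that $\Lambda_n(K)=1-1/n$ for every $n$.

This proves the statement for sets. Applying it to the unit ball proves the statement for spaces. Finally, if $\Lambda(X)<1$, then $\Lambda_n(X)\le\Lambda(X)<1-1/n$ for large $n$. ∎

## 4. Consequences

We first show that near equality in Jensen's inequality produces almost diametral sets.

**Lemma 7.** *Let $\xi,\xi'$ be independent, identically distributed, finitely valued random vectors in $X$. Suppose that, for some $\delta\ge0$,*
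$$\mathbb E\xi=0,\qquad\mathbb E\|\xi\|^2=1,\qquad\mathbb E\|\xi-\xi'\|^2=1+\delta^2.$$
*Let $n\ge2$ and $\eta=7n^2\delta$. Then there are $x_1,\dots,x_n\in X$ and $f_1,\dots,f_n\in B_{X^*}$ such that*
$$1-\eta\le f_i(x_i-x_j)\le\|x_i-x_j\|\le1+\eta\qquad(i\ne j).\tag{6}$$
*In particular, $\Lambda_n(X)\ge1-1/n-2\eta$.*

*Proof.* Put $\rho=\|\xi\|$, $\rho'=\|\xi'\|$ and $Z=\|\xi-\xi'\|$. Jensen's inequality gives $\mathbb E[Z\mid\xi]\ge\rho$. Hence
$$\mathbb E(Z-\rho)^2\le\mathbb EZ^2-\mathbb E\rho^2=\delta^2.$$
The same holds for $\rho'$, so $2\operatorname{Var}\rho=\mathbb E(\rho-\rho')^2\le4\delta^2$. Since $0\le\mathbb E\rho\le1$,
$$\mathbb E(\rho-1)^2=2(1-\mathbb E\rho)\le2\operatorname{Var}\rho\le4\delta^2.$$
It follows that $\mathbb E|Z-1|\le3\delta$.

For each value $x$ of $\xi$, choose $f_x\in B_{X^*}$ with $f_x(x)=\|x\|$. Put $F=f_\xi(\xi-\xi')$. Then $F\le Z$ and $\mathbb EF=\mathbb E\rho$. Thus $\mathbb E|Z-F|\le\delta$, and $\mathbb E|F-1|\le4\delta$.

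For independent copies $\xi_1,\dots,\xi_n$ of $\xi$, the quantity
$$\sum_{i\ne j}\Big(\big|\|\xi_i-\xi_j\|-1\big|+\big|f_{\xi_i}(\xi_i-\xi_j)-1\big|\Big)$$
has expectation at most $\eta$. Some outcome therefore satisfies (6).

For the last assertion we may assume $\eta<1$. Given a convex combination $b=\sum_j a_jx_j$, choose $i$ with $a_i\le1/n$. Then $f_i(x_i-b)\ge(1-1/n)(1-\eta)$. Consequently
$$\Lambda_n(X)\ge\Big(1-\frac1n\Big)\frac{1-\eta}{1+\eta}\ge1-\frac1n-2\eta.\qquad∎$$

**Proof of Theorem C.** If $\Lambda_{\rm fin}(X)=1$, then $\Lambda(X)=1$. Otherwise $X$ is reflexive by Theorem A, and Amir's argument applies, as follows. For a bounded set $A$, the sets
$$\{b\in\overline{\operatorname{conv}}A:\|b-a\|\le\Lambda_{\rm fin}(X)\operatorname{diam}A\},\qquad a\in A,$$
are weakly compact and have the finite intersection property. They have a common point, so $r(A)\le\Lambda_{\rm fin}(X)\operatorname{diam}A$.

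Thus $\Lambda=\Lambda_{\rm fin}$ for every Banach space. If $Y$ is finitely representable in $X$, then $\Lambda_{\rm fin}(Y)\le\Lambda_{\rm fin}(X)$ by definition, and so $\Lambda(Y)\le\Lambda(X)$. This proves (1)⇒(3). The implication (1)⇒(2) is immediate.

*(2)⇒(4).* Suppose $\Lambda_n(X)\le1-1/n-\gamma$ with $\gamma>0$. By Jensen's inequality, every nonconstant $\xi$ can be centred and normalised as in Lemma 7. That lemma gives $14n^2\delta\ge\gamma$. So (4) holds with
$$\kappa=1+\Big(\frac{\gamma}{14n^2}\Big)^2.\tag{7}$$

*(3)⇒(4).* Suppose (4) fails. Then $\delta$ in Lemma 7 can be arbitrarily small. For every $n\ge2$, choose $x_1^n,\dots,x_n^n$ satisfying (6) with $\eta\le1/n$. Translate so that $x_1^n=0$, and put $x_i^n=0$ for $i>n$.

Let $x_i$ be the class of $(x_i^n)_n$ in the ultrapower $X_{\mathcal U}$. By (6),
$$\|x_i-x_j\|=1\quad(i\ne j),\qquad\operatorname{dist}\big(x_i,\operatorname{conv}\{x_1,\dots,x_{i-1}\}\big)=1\quad(i\ge2).$$
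The closed convex hull $A$ of the $x_i$ therefore has $r(A)=\operatorname{diam}A=1$. Since $X_{\mathcal U}$ is finitely representable in $X$, (3) fails.

*(4)⇒(1).* Let $P$ be finite, and let $\mu$ range over the probability vectors on $P$. The expression $\sum_p\mu(p)\|p-b\|^2$ is continuous, convex in $b$ and affine in $\mu$. The minimax theorem gives
$$r(P)^2=\max_\mu\ \min_{b\in\operatorname{conv}P}\ \sum_{p\in P}\mu(p)\|p-b\|^2.$$
Taking $b$ to be the mean of $\mu$ bounds this by $\kappa^{-1}(\operatorname{diam}P)^2$. Hence $\Lambda(X)=\Lambda_{\rm fin}(X)\le\kappa^{-1/2}<1$. ∎

**Proof of Corollary D.** The first assertion follows from Theorem A, Enflo's renorming theorem and the uniform normal structure of uniformly convex spaces.

Suppose the second assertion fails for some $\lambda<1$. For every integer $k\ge2$, choose $X_k$ with $\Lambda(X_k)\le\lambda$ for which the conclusion fails with $q=C=k$. By (7), all the $X_k$ satisfy condition (4) of Theorem C with the same $\kappa>1$. Summing over coordinates shows that their $\ell_2$-sum $Y$ satisfies it too. By Theorems C and A, $Y$ is superreflexive.

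Pisier's theorem [18] states that every superreflexive space has an equivalent norm with modulus of convexity of power type. Thus $Y$ satisfies the conclusion for some $q$ and $C$. Restricting that norm to $X_k$ with $k\ge\max(q,C)$ gives a contradiction. ∎

This compactness argument gives no explicit estimate of $q$ in terms of $\lambda$.

## 5. Two complements

### Optimality of Theorem B

James [13] constructed a nonreflexive space $X$ that is uniformly nonoctahedral. That is, for some $\delta>0$,
$$\min_{\pm}\|x\pm y\pm z\|\le3-\delta\qquad(x,y,z\in B_X).$$
Suppose the conclusion of Theorem B held in $B_X$, with $n=6$, for all proper subsets that are unions of at most two arcs. Rescale the six points to have diameter $1$, and put
$$x=p_1-p_3,\qquad y=p_2-p_5,\qquad z=p_4-p_6.$$
In any signed sum of $x,y,z$, the three indices carrying a plus sign include exactly one of $1$ and $3$. They therefore form neither $\{1,3,5\}$ nor $\{2,4,6\}$, so they form a union of at most two arcs. Every signed sum would then have norm greater than $3\lambda$. This is impossible for $\lambda$ close to $1$.

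### Relative barycenters

In [3], a metric space *has $\lambda$-barycenters up to diameter $\Delta$* if the following holds. For all finite sets $P,Q$ with $\operatorname{diam}P\le\Delta$ and $\operatorname{diam}(P\cup Q)\le2\Delta$, there is a point $b$ with
$$d(b,p)\le\lambda\operatorname{diam}P\quad(p\in P),\qquad d(b,q)\le\operatorname{diam}(P\cup\{q\})\quad(q\in Q).\tag{8}$$
This definition does not mention convex hulls. In smooth Banach spaces it is nevertheless equivalent to the condition studied here.

**Proposition 8.** *Let the norm of $X$ be Gâteaux differentiable away from $0$. Let $\frac12\le\lambda<1$ and $\Delta>0$. Then $X$ has $\lambda$-barycenters up to diameter $\Delta$ if and only if $\Lambda(X)\le\lambda$. In that case $X$ is superreflexive.*

*Proof.* Every $b\in\operatorname{conv}P$ satisfies the second condition in (8). This proves sufficiency.

Conversely, fix a finite set $P$. By scaling, (8) has a solution $b_Q$ for every finite $Q\subset X$. Order the sets $Q$ by inclusion, and let $b\in X^{**}$ be a weak\* cluster point of the bounded net $(b_Q)$. By weak\* lower semicontinuity of the norm, $b$ satisfies (8) for all $p\in P$ and all $q\in X$.

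Let $f$ be a norm-one functional attaining its norm at a unit vector $u$. Then $f$ is the derivative of the norm at $u$. Taking $q=-tu$ and letting $t\to\infty$ gives
$$t+b(f)\le\|b+tu\|\le\max_{p\in P}\|p+tu\|=t+\max_{p\in P}f(p)+o(1).$$
Norm-attaining functionals are dense by the Bishop–Phelps theorem. Hence $b(f)\le\max_Pf$ for every $f\in X^*$. Since $\operatorname{conv}P$ is weak\* compact, separation gives $b\in\operatorname{conv}P$.

Thus $\Lambda_{\rm fin}(X)\le\lambda$, and Theorems C and A finish the proof. ∎

Smoothness cannot be dropped. The space $\ell_\infty$ is injective, so it has $\lambda$-barycenters for some $\lambda<1$ [3].
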